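\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times,esint}
\usepackage{microtype}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\allowdisplaybreaks[4]
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Df}{\mathcal{D}}

\begin{document}
\title[Ginzburg--Landau Solutions above the Eckhaus Threshold]
{Finite Energy and Liouville Theorems for Entire Ginzburg--Landau Solutions above the Eckhaus Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u\colon\R^N\to\C$, $N\geq2$, be an entire solution of $-\Delta u=u(1-|u|^2)$. We prove that if
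\[
 \liminf_{|x|\to\infty}|u(x)|^2>\frac23,
\]
then $u$ is a plane wave, a planar vortex solution of finite potential energy, or the Galilean transform of a subsonic Gross--Pitaevskii traveling wave of finite energy. The constant $2/3$ cannot be lowered. In particular, for $N\geq3$ every solution with $|u|\to1$ is constant, and in every dimension a subsonic traveling wave that tends to one has finite energy. For $N\geq7$ we show that the last statement fails at every supersonic speed. We also treat unbounded vortex sets, and deduce the natural energy growth $R^{N-2}\log R$ from a bound on the volume of the vortex core. No energy bound, stability or minimality is assumed. The proof rests on a Caccioppoli inequality relative to plane waves that requires only a lower bound for the modulus. It identifies all blow-downs of the phase as subsonic potential flows and leads to an excess decay estimate at large scales.
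\end{abstract}

\maketitle

\section{Introduction}
Critical points of the Ginzburg--Landau energy are described, at the scale of the coherence length, by solutions of
\begin{equation}\label{eq:GL}
 -\Delta u=u(1-|u|^2)\quad\text{in }\R^N,\qquad u\colon\R^N\to\C .
\end{equation}
Most of the theory of \eqref{eq:GL} starts from an integral hypothesis. In the plane this is the finiteness of the potential energy, under which Brezis, Merle, and Rivi\`ere \cite{BMR} proved that $|u|\to1$ and
\begin{equation}\label{eq:quant}
 \int_{\R^2}(1-|u|^2)^2\dd x=2\pi\deg(u,\infty)^2 .
\end{equation}
For $N\geq3$ one usually assumes that the energy in $B_R$ is $O(R^{N-2}\log R)$; see \cite{SS,PS,LZmin}. It is a basic problem to decide when such bounds follow from the equation and from qualitative information on $|u|$.

For $N=2$, the question whether $|u|\to1$ implies finite potential energy is \cite[Problem~2]{BMR} and \cite[Open Problem~2.5]{Brezis}. Chen, Wei, Yan, and Yang \cite{CWYY} recently showed that it does, and another proof is given in \cite{LYYYZ}. Under the same condition, Chen, Liu, Wei, and Yang \cite{CLWY} found nonradial solutions, and Liu and Zhao \cite{LZstable} classified the stable ones. Less is known in higher dimensions. Farina \cite{FarinaClass} proved that local minimizers with $|u|\to1$ are constant when $N=3$ or $4$. He also proved that solutions of finite potential energy are constant for all $N\geq3$ \cite{FarinaTwo,FarinaLiouville}.

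The value one is not the only possible modulus at infinity. For $|\kappa|<1$ and $\mu=1-|\kappa|^2$, the \emph{plane waves} $\sqrt\mu\,e^{i(\kappa\cdot x+\alpha)}$ solve \eqref{eq:GL}. They are stable exactly when $\mu\geq2/3$, which is the Eckhaus threshold \cite{Eckhaus}. The energy density relative to such a wave is
\[
 e_\kappa(u):=\frac12|\nabla u-i\kappa u|^2+\frac14\bigl(1-|\kappa|^2-|u|^2\bigr)^2 .
\]
The Galilean transformation
\begin{equation}\label{eq:Galilei}
 u(x)=\sqrt\mu\,e^{i\kappa\cdot x}\psi(\sqrt\mu\,x),\qquad c=\frac{2\kappa}{\sqrt\mu},
\end{equation}
turns \eqref{eq:GL} into the equation for Gross--Pitaevskii traveling waves,
\begin{equation}\label{eq:TW}
 ic\cdot\nabla\psi+\Delta\psi+\psi(1-|\psi|^2)=0 .
\end{equation}
The wave $\psi$ has finite energy if and only if $e_\kappa(u)\in L^1$. It is subsonic, that is $|c|<\sqrt2$, if and only if $\mu>2/3$. Nonconstant waves of finite energy exist for all $0<|c|<\sqrt2$ \cite{Maris,GLQW}, and they do not exist for $|c|>\sqrt2$ \cite{Gravejat}. Their asymptotic theory \cite{GravejatDecay} again takes the finiteness of the energy as a hypothesis. The general form of the problem of Brezis, Merle, and Rivi\`ere is therefore the following.
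\begin{center}
\textbf{Which information on $|u|$ at infinity forces a solution of \eqref{eq:GL}\\ to have finite energy relative to a plane wave?}
\end{center}
We show that a lower bound suffices in every dimension, and we determine the optimal constant.

\begin{theorem}\label{thm:main}
Let $N\geq2$, and let $u\in C^\infty(\R^N;\C)$ satisfy \eqref{eq:GL} and
\begin{equation}\label{eq:liminf}
 \liminf_{|x|\to\infty}|u(x)|^2>\frac23 .
\end{equation}
Then there is $\kappa\in\R^N$, with $|\kappa|^2<1/3$, such that
\[
 \int_{\R^N}\bigl(1-|\kappa|^2-|u|^2\bigr)^2\dd x<\infty
\]
and exactly one of the following holds.
\begin{enumerate}
\item[(i)] $u$ is a plane wave with wave vector $\kappa$.
\item[(ii)] $N=2$, $\kappa=0$, $\deg(u,\infty)\neq0$, and \eqref{eq:quant} holds.
\item[(iii)] $\kappa\neq0$ and $0<\int_{\R^N}e_\kappa(u)\dd x<\infty$.
\end{enumerate}
Case \textup{(i)} occurs if and only if $\inf_{\R^N}|u|^2>2/3$.
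\end{theorem}

Neither the modulus nor the phase gradient is assumed to have a limit. The theorem of \cite{CWYY} is the case $N=2$, $|u|\to1$. For planar solutions of nonzero degree, Theorem~\ref{thm:main} shows that \eqref{eq:liminf} is enough for the classification results of Mironescu \cite{Mironescu} and of Liu and Zhao \cite{LZstable}. It also has the following consequences.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(a)] If $N\geq3$, every solution of \eqref{eq:GL} with $|u|\to1$ at infinity is constant.
\item[(b)] If $N\geq2$ and $|c|<\sqrt2$, every smooth solution of \eqref{eq:TW} with $\psi\to1$ at infinity has finite energy.
\item[(c)] If $N\geq3$, every stable solution of \eqref{eq:GL} satisfying \eqref{eq:liminf} is a plane wave.
\end{enumerate}
\end{corollary}

Part (a) removes both the minimality assumption and the restriction on the dimension from \cite{FarinaClass}.

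Vortex filaments, such as the helices of \cite{DDMR}, have unbounded zero sets and do not satisfy \eqref{eq:liminf}. For them the energy is controlled by the volume of the core.

\begin{theorem}\label{thm:core}
Let $N\geq2$, $2/3<\theta<1$, and $0\leq a\leq N-2$. Let $u$ be a smooth solution of \eqref{eq:GL} such that
\begin{equation}\label{eq:core}
 \bigl|\{|u|^2<\theta\}\cap B_r(x)\bigr|\leq Mr^a\qquad\forall\,x\in\R^N,\ r\geq1 .
\end{equation}
Then there is a unique $\kappa$ with $|\kappa|^2<1/3$ such that, for all $x\in\R^N$ and $r\geq1$,
\begin{equation}\label{eq:growth}
 \int_{B_r(x)}e_\kappa(u)\dd y\leq C\,V_a(r),\qquad
 V_a(r):=\begin{cases}r^a,&a<N-2,\\ r^{N-2}(1+\log r),&a=N-2.\end{cases}
\end{equation}
Moreover, $\kappa=0$ if and only if $\sup|u|=1$. In that case $u$ is constant if $a<N-2$, while for $a=N-2$
\begin{equation}\label{eq:potential}
 \int_{B_r(x)}(1-|u|^2)^2\dd y\leq Cr^{N-2}.
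\end{equation}
The constant $C$ depends only on $N$, $\theta$, $a$, and $M$.
\end{theorem}

For example, suppose that $|u(x)|\to1$ uniformly as the distance from $x$ to a finite union of affine subspaces tends to infinity. If the subspaces have codimension two, then $u$ has the natural energy growth. If they have codimension at least three, then $u$ is constant.

The next result shows that $2/3$ is the correct threshold.

\begin{theorem}\label{thm:sharp}
Let $0<\mu<2/3$.
\begin{enumerate}
\item[(a)] For every $N\geq2$, equation \eqref{eq:GL} has a solution with $\inf|u|^2>\mu$ such that $\int(\lambda-|u|^2)^2\dd x=\infty$ for every $\lambda\in\R$.
\item[(b)] For every $N\geq7$, it has a solution with $|u|^2\to\mu$ at infinity and $\int(\mu-|u|^2)^2\dd x=\infty$. More precisely, for every $|c|>\sqrt2$, equation \eqref{eq:TW} has a solution with $\psi\to1$ and $1-|\psi|^2\notin L^2$.
\end{enumerate}
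\end{theorem}

The examples in (a) are the classical periodic ones.

\medskip
\noindent{\bf Remark}: We do not settle the borderline case $\liminf|u|^2=2/3$, Theorem~\ref{thm:sharp}(b) for $N\leq6$, or the instability of the solutions in case (iii) when $N=2$. Nor do we show that minimality alone implies \eqref{eq:core}; this would remove the growth hypothesis from the classification of minimizers in $\R^4$ in \cite{LZmin}.
\medskip

Theorems~\ref{thm:main} and~\ref{thm:core} are deduced from an estimate for a forced amplitude--phase system. Fix $2/3<\theta<1$ and $K\geq1$. We call $(\rho,k,F,g)$ \emph{admissible} if $\rho\in C^2(\R^N)$, $k\in C^0(\R^N;\R^N)$, $F\in L^2_{\rm loc}(\R^N;\R^N)$, $g\in L^2_{\rm loc}(\R^N)$,
\[
 \sqrt\theta\leq\rho\leq1,\qquad |k|+|\nabla\rho|\leq K,
\]
and, in the sense of distributions,
\begin{equation}\label{eq:system}
 -\Delta\rho+\rho\bigl(|k|^2+\rho^2-1\bigr)=g,\qquad \Div(\rho^2k-F)=0 .
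\end{equation}
The field $k$ need not be a gradient. The \emph{defect} and the \emph{excess} in a ball $B$ are
\begin{align*}
 \Df(B)&:=\inf_{\phi\in H^1(B)}\fint_B\bigl(|k-\nabla\phi|^2+|F|^2+g^2\bigr)\dd x,\\
 \Ex_\kappa(B)&:=\fint_B\bigl(|k-\kappa|^2+(\rho^2+|\kappa|^2-1)^2+|\nabla\rho|^2\bigr)\dd x,
 \qquad \Ex(B):=\min_{\kappa\in\R^N}\Ex_\kappa(B).
\end{align*}

\begin{theorem}\label{thm:phase}
Let $(\rho,k,F,g)$ be admissible and let $x_0\in\R^N$. Suppose that $\Df(B_r(x_0))\leq\omega(r)$ for all $r\geq1$, where $r\omega(r)$ is nonincreasing. Then there is $\kappa$, with $|\kappa|^2\leq1-\theta$, such that
\[
 \Ex_\kappa(B_r(x_0))\leq C(N,\theta,K)\,\omega(r)\qquad\forall\,r\geq1 .
\]
\end{theorem}

There are two obstacles to extending the argument of \cite{CWYY}. Its main tools, the Kelvin inversion and the cutoff of the translation fields, are two-dimensional. In addition, the pointwise coercivity of the Jacobi form needs the subsonic condition $2|k|^2<\rho^2$, which the Bernstein bound $|\nabla u|^2\leq1-|u|^2$ provides only where $|u|^2>\sqrt3-1$.

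Instead of linearizing at $u$, we compare $u$ directly with a plane wave. Put $m=k-\kappa$ and $\sigma=\rho^2-\mu$. A suitable combination of the two equations in \eqref{eq:system} produces the expression
\begin{equation}\label{eq:key}
 \Bigl(\rho^2+\frac\sigma2\Bigr)|m|^2+2\sigma\,\kappa\cdot m+\frac{\sigma^2}2
 \geq\frac32\Bigl(\rho^2+\mu-\frac43\Bigr)|m|^2+\frac12(\sigma+2\kappa\cdot m)^2 .
\end{equation}
It is coercive when $\rho^2>2/3$ and $\mu\geq2/3$, however large $m$ may be. The resulting Caccioppoli inequality shows that every blow-down of the phase is an entire subsonic potential flow, and hence affine. A second compactness argument improves the excess from one scale to a smaller one, and we iterate this improvement starting from infinity.

The use of a Caccioppoli inequality relative to affine states comes from the partial regularity theorem of Evans \cite{Evans}. The iteration over large scales follows the compactness method of Avellaneda and Lin \cite{AL}. The idea of regarding the phase equation as a forced potential flow is taken from \cite{CWYY}.

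In Section~\ref{sec:phase} we prove Theorem~\ref{thm:phase}. In Section~\ref{sec:GL} we truncate the polar coordinates of $u$, estimate the defect by the volume of the core, and prove Theorems~\ref{thm:core} and~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:sharp} contains the proof of Theorem~\ref{thm:sharp}.

\bigskip
\noindent\textbf{Notation}: We write $B_r=B_r(0)$, $|A|$ for Lebesgue measure, and $\fint$ for averages. The dot between complex numbers is the real scalar product. We write $x=(x_1,x')$, and $\nabla'$, $\Delta'$ act in $x'$. Constants $C$ may change from line to line.

\section{A large-scale phase theorem}\label{sec:phase}

In this section all quadruples are admissible, and constants depend only on $N$, $\theta$, and $K$ unless otherwise stated.

\begin{lemma}\label{lem:Cacc}
Let $|\kappa|^2\leq1/3$, and set $\mu=1-|\kappa|^2$ and $\sigma=\rho^2-\mu$. For every ball $B_r(x)$ and every $\varphi\in H^1(B_{2r}(x))$,
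\[
 \Ex_\kappa(B_r(x))\leq C\fint_{B_{2r}(x)}
 \Bigl(\frac{\varphi^2+\sigma^2}{r^2}+|k-\kappa-\nabla\varphi|^2+|F|^2+g^2\Bigr)\dd y .
\]
\end{lemma}

\begin{proof}
Set $m=k-\kappa$ and $w=m-\nabla\varphi$. Choose $\zeta\in C_c^\infty(B_{2r}(x);[0,1])$ with $\zeta=1$ on $B_r(x)$ and $|\nabla\zeta|\leq2/r$. Since $\rho^2k-\mu\kappa=\rho^2m+\sigma\kappa$, testing the second equation in \eqref{eq:system} with $\zeta^2\varphi$ gives
\begin{equation}\label{eq:C1}
 \int\zeta^2\bigl(\rho^2|m|^2+\sigma\,\kappa\cdot m\bigr)
 =\int\zeta^2F\cdot m+\int(\rho^2m+\sigma\kappa-F)\cdot(\zeta^2w-2\zeta\varphi\nabla\zeta).
\end{equation}
Next we test the first equation with $\zeta^2\sigma/(2\rho)$. Because
\[
 |k|^2+\rho^2-1=|m|^2+2\kappa\cdot m+\sigma,\qquad
 \nabla\frac{\sigma}{2\rho}=\frac12\Bigl(1+\frac\mu{\rho^2}\Bigr)\nabla\rho,
\]
we obtain
\begin{equation}\label{eq:C2}
 \int\zeta^2\Bigl[\frac12\Bigl(1+\frac\mu{\rho^2}\Bigr)|\nabla\rho|^2+\frac\sigma2|m|^2+\sigma\,\kappa\cdot m+\frac{\sigma^2}2\Bigr]
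 =\int\frac\sigma\rho\Bigl(\frac{\zeta^2g}2-\zeta\nabla\rho\cdot\nabla\zeta\Bigr).
\end{equation}
The sum of the two left-hand sides contains the expression on the left of \eqref{eq:key}. That expression equals
\[
 \Bigl(\rho^2+\frac\sigma2\Bigr)|m|^2-2(\kappa\cdot m)^2+\frac12(\sigma+2\kappa\cdot m)^2,
\]
and $\rho^2+\sigma/2-2|\kappa|^2=\frac32(\rho^2+\mu-\frac43)$. This proves \eqref{eq:key}. Since $\rho^2+\mu-\frac43\geq\theta-\frac23>0$, the sum of the left-hand sides of \eqref{eq:C1} and \eqref{eq:C2} is at least
\[
 C^{-1}\int\zeta^2\bigl(|m|^2+\sigma^2+|\nabla\rho|^2\bigr).
\]
Young's inequality on the right-hand sides completes the proof.
\end{proof}

The next lemma shows that the excess is small on large balls. No smallness of $k$ is assumed.

\begin{lemma}\label{lem:flat}
For every $\varepsilon>0$ there is an integer $n=n(N,\theta,K,\varepsilon)\geq1$ such that
\[
 r\geq n\quad\text{and}\quad\Df(B_{nr})\leq n^{-N-1}
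 \qquad\Longrightarrow\qquad\Ex(B_r)\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
Suppose that for each $n$ the implication fails for some admissible quadruple and some $r_n\geq n$. Let $\Ex^n$ denote the excess of this quadruple, and let $(\rho_n,k_n,F_n,g_n)(y)$ be its value at $x=r_ny$. There are $\phi_n\in H^1(B_n)$, with mean zero on $B_1$, such that
\[
 \int_{B_n}\bigl(|k_n-\nabla\phi_n|^2+|F_n|^2+g_n^2\bigr)\dd y\leq\frac Cn .
\]
After passing to a subsequence, $\phi_n\to\Phi$ in $L^2_{\rm loc}(\R^N)$, and
\[
 k_n\rightharpoonup\nabla\Phi,\qquad\rho_n^2k_n\rightharpoonup J\qquad\text{weakly-$*$ in }L^\infty(\R^N).
\]
Thus $\Phi$ is Lipschitz and $\Div J=0$.

We first show that $\Phi$ is subsonic. Let $0\leq\zeta\in C_c^\infty(\R^N)$. The first equation in \eqref{eq:system} gives
\[
 \int\zeta\rho_n|k_n|^2=\int\zeta\rho_n(1-\rho_n^2)+r_n^{-2}\int\rho_n\Delta\zeta+\int\zeta g_n .
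\]
We have $\rho_n\geq\sqrt\theta$, and $t(1-t^2)$ is decreasing for $t\geq\sqrt\theta$. Hence $\limsup\int\zeta|k_n|^2\leq(1-\theta)\int\zeta$. By weak lower semicontinuity,
\begin{equation}\label{eq:subsonic}
 |\nabla\Phi|^2\leq1-\theta\quad\text{a.e. in }\R^N .
\end{equation}

Next we identify $J$. Let $\ell$ be an affine function whose gradient $\kappa$ satisfies $|\kappa|^2\leq1-\theta$. Lemma~\ref{lem:Cacc}, with $\varphi(x)=r_n(\phi_n-\ell)(x/r_n)$, yields
\begin{equation}\label{eq:limitCacc}
 \limsup_{n\to\infty}\Ex^n_\kappa\bigl(B_{tr_n}(r_ny)\bigr)\leq\frac C{t^2}\fint_{B_{2t}(y)}(\Phi-\ell)^2
 \qquad\forall\,y\in\R^N,\ t>0 .
\end{equation}
Put $A(p)=(1-|p|^2)p$. Since $|\rho^2k-A(\kappa)|\leq|k-\kappa|+\bigl|\rho^2+|\kappa|^2-1\bigr|$, it follows that
\[
 \Bigl|\fint_{B_t(y)}J-A(\kappa)\Bigr|^2\leq\frac C{t^2}\fint_{B_{2t}(y)}(\Phi-\ell)^2 .
\]
Almost every $y$ is a Lebesgue point of $J$ at which $\Phi$ is differentiable and \eqref{eq:subsonic} holds. At such a point we take $\ell$ tangent to $\Phi$ and let $t\to0$. This gives $J=A(\nabla\Phi)$ almost everywhere, so
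\[
 \Div A(\nabla\Phi)=0\quad\text{in }\R^N .
\]

On the convex set $\{|p|^2\leq1-\theta\}$, the eigenvalues of the symmetric matrix $DA(p)$ lie in $[3\theta-2,1]$. For each $h\in\R^N$, the bounded function $\Phi(\cdot+h)-\Phi$ therefore solves a linear uniformly elliptic equation in divergence form on $\R^N$. By the De Giorgi--Nash--Moser estimate \cite[Chapter~8]{GT}, it is constant. Hence $\Phi$ is affine. Taking $\ell=\Phi$, $y=0$, and $t=1$ in \eqref{eq:limitCacc}, we get $\Ex^n(B_{r_n})\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:decay}
There are $\tau\in(0,\frac14)$ and $n_0\geq1$ such that, if $r\geq n_0$ and $\Ex(B_r)\leq1/n_0$, then
\[
 \Ex(B_{\tau r})\leq\frac12\Ex(B_r)+n_0\Df(B_r).
\]
\end{lemma}

\begin{proof}
Fix $\tau\in(0,\frac14)$, to be chosen below, and suppose that no $n_0$ works. Then there are admissible quadruples and radii $r_n\geq n$ with
\begin{equation}\label{eq:contra}
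 \varepsilon_n^2:=\Ex^n(B_{r_n})\leq\frac1n,\qquad
 \Ex^n(B_{\tau r_n})>\frac12\varepsilon_n^2+n\Df^n(B_{r_n}).
\end{equation}
Since $\Ex^n(B_{\tau r_n})\leq\tau^{-N}\varepsilon_n^2$, we have $\varepsilon_n>0$ and $\Df^n(B_{r_n})=o(\varepsilon_n^2)$. Let $\kappa_n$ attain the minimum in $\Ex^n(B_{r_n})$. Then $\mu_n:=1-|\kappa_n|^2\geq\theta-\varepsilon_n$. We may thus assume that $\kappa_n\to\kappa$, with $\mu:=1-|\kappa|^2\geq\theta$.

Rescale by $x=r_ny$ as in the previous proof, and set
\[
 m_n=\frac{k_n-\kappa_n}{\varepsilon_n},\qquad s_n=\frac{\rho_n^2-\mu_n}{\varepsilon_n}.
\]
Then
\[
 \fint_{B_1}\Bigl(|m_n|^2+s_n^2+\frac{|\nabla\rho_n|^2}{\varepsilon_n^2r_n^2}\Bigr)\dd y=1 .
\]
There are $\varphi_n\in H^1(B_1)$ of mean zero such that $m_n-\nabla\varphi_n$, $F_n/\varepsilon_n$, and $g_n/\varepsilon_n$ tend to zero in $L^2(B_1)$. Along a subsequence, $\varphi_n\to\varphi$ weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$, and $s_n\rightharpoonup s$ in $L^2(B_1)$. Also $\rho_n\to\sqrt\mu$ strongly in $L^2(B_1)$. The system \eqref{eq:system} reads
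\begin{gather*}
 -\frac{\Delta\rho_n}{\varepsilon_nr_n^2}+\rho_n\bigl(\varepsilon_n|m_n|^2+2\kappa_n\cdot m_n+s_n\bigr)=\frac{g_n}{\varepsilon_n},\\
 \Div\Bigl(\rho_n^2m_n+s_n\kappa_n-\frac{F_n}{\varepsilon_n}\Bigr)=0 .
\end{gather*}
The term containing $\Delta\rho_n$ is $O(1/r_n)$ in $H^{-1}(B_1)$, and $\varepsilon_n|m_n|^2\to0$ in $L^1(B_1)$. In the limit we obtain $s=-2\kappa\cdot\nabla\varphi$ and
\[
 \Div\bigl((\mu I-2\kappa\otimes\kappa)\nabla\varphi\bigr)=0\quad\text{in }B_1 .
\]
The coefficients are constant, with eigenvalues in $[3\theta-2,1]$. If $\ell$ is the first-order Taylor polynomial of $\varphi$ at the origin, then $|\nabla\ell|\leq C$ and $|\varphi(y)-\ell(y)|\leq C|y|^2$ in $B_{1/2}$, with $C$ independent of $\tau$.

Let $\kappa_n'=\kappa_n+\varepsilon_n\nabla\ell$. For large $n$ we have $|\kappa_n'|^2\leq1/3$, and $\rho_n^2+|\kappa_n'|^2-1=O(\varepsilon_n)$ in $L^2(B_1)$. Apply Lemma~\ref{lem:Cacc} on $B_{\tau r_n}$, with the vector $\kappa_n'$ and the function $\varepsilon_nr_n(\varphi_n-\ell)(x/r_n)$. Since $r_n\to\infty$, we find
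\[
 \limsup_{n\to\infty}\frac{\Ex^n(B_{\tau r_n})}{\varepsilon_n^2}
 \leq\frac C{\tau^2}\fint_{B_{2\tau}}(\varphi-\ell)^2\dd y\leq C_0\tau^2,
\]
where $C_0=C_0(N,\theta)$. If $C_0\tau^2\leq1/4$, this contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
We may take $x_0=0$. The function $\omega$ is nonincreasing, and $\Ex(B)\leq\Ex_0(B)\leq K^2+1$ for every ball. Let $\tau$ and $n_0$ be as in Lemma~\ref{lem:decay}. Let $n$ be given by Lemma~\ref{lem:flat} with $\varepsilon=1/n_0$, and set $r_0=\max\{n,n_0\}$. We claim that
\begin{equation}\label{eq:step}
 \Ex(B_{\tau r})\leq\frac12\Ex(B_r)+C\omega(r)\qquad\forall\,r\geq r_0 .
\end{equation}
If $\omega(r)>n^{-N-1}$, this follows from the boundedness of the excess. Otherwise $\Df(B_{nr})\leq n^{-N-1}$, and it follows from the two lemmas.

Iterating \eqref{eq:step} from the radius $\tau^{-j}r$ down to $r\geq r_0$, we get
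\[
 \Ex(B_r)\leq2^{-j}(K^2+1)+2C\omega(r).
\]
Letting $j\to\infty$ gives $\Ex(B_r)\leq C\omega(r)$ for $r\geq r_0$. For $1\leq r\leq r_0$ the same bound follows from $\Ex(B_r)\leq r_0^N\Ex(B_{r_0})$.

Let $\kappa_r$ attain the minimum in $\Ex(B_r)$. Comparison with the mean of $k$ on $B_r$ shows that $|\kappa_r|\leq C$ and $|\kappa_r-\kappa_{2r}|^2\leq C\omega(r)$. Since $\omega(2^jr)\leq2^{-j}\omega(r)$, the sequence $\kappa_{2^j}$ converges to some $\kappa$, and $|\kappa_{2^j}-\kappa|^2\leq C\omega(2^j)$. Hence $\Ex_\kappa(B_{2^j})\leq C\omega(2^j)$. For general $r\geq1$ we use the ball $B_{2^j}$ with $r\leq2^j<2r$. Finally, $\fint_{B_r}\rho^2\to1-|\kappa|^2$ as $r\to\infty$, so $|\kappa|^2\leq1-\theta$.
\end{proof}

\section{The Ginzburg--Landau equation}\label{sec:GL}

\subsection{Pointwise bounds and polar coordinates}
Every entire solution of \eqref{eq:GL} satisfies $|u|\leq1$; see \cite{BrezisComments}. By interior estimates, each derivative of $u$ is bounded by a constant that depends only on its order and on $N$. In particular, the set of entire solutions is compact in $C^\infty_{\rm loc}$.

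The current $j=iu\cdot\nabla u$ and the stress tensor $T_{il}=\partial_iu\cdot\partial_lu-e_0(u)\delta_{il}$ are divergence free. The latter fact implies the standard monotonicity formula:
\begin{equation}\label{eq:mono}
 r\longmapsto r^{2-N}\int_{B_r(x)}e_0(u)\dd y\quad\text{is nondecreasing}.
\end{equation}
On $\{u\neq0\}$, the field $k=j/|u|^2$ is locally the gradient of the phase. On that set, $\rho=|u|$ and $k$ satisfy \eqref{eq:system} with $F=0$ and $g=0$, and
\begin{equation}\label{eq:polar}
 e_\kappa(u)=\frac12|\nabla\rho|^2+\frac12\rho^2|k-\kappa|^2+\frac14(\rho^2+|\kappa|^2-1)^2 .
\end{equation}

\begin{proposition}\label{prop:Liouville}
An entire solution with $\inf|u|^2>2/3$ is a plane wave.
\end{proposition}

\begin{proof}
The phase is globally defined, so $(|u|,j/|u|^2,0,0)$ is admissible and has zero defect in every ball. Theorem~\ref{thm:phase} with $\omega=0$ gives $e_\kappa(u)\equiv0$ for some $\kappa$.
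\end{proof}

\subsection{The truncated phase}
Assume \eqref{eq:core}, and let constants depend on $N$, $\theta$, $a$, and $M$. Fix $2/3<\theta_0<\theta_1<\theta$, and a smooth function $\chi_0\colon\R\to[0,1]$ that vanishes on $(-\infty,\theta_0]$ and equals one on $[\theta_1,\infty)$. With $\chi=\chi_0(|u|^2)$, we now define
\[
 \rho:=\chi|u|+1-\chi,\qquad k:=\chi\frac j{|u|^2},\qquad F:=\rho^2k-j,
\]
and we define $g$ by the first equation in \eqref{eq:system}. These functions are smooth on $\R^N$. They form an admissible quadruple, with $\theta_0$ in place of $\theta$ and with $K=K(N,\theta)$. Set
\[
 Z:=\{|u|^2\leq\theta_1\},\qquad\Omega_{il}:=\partial_ik_l-\partial_lk_i .
\]
Outside $Z$, the functions $\rho$ and $k$ are the modulus and the phase gradient of $u$. Therefore
\begin{equation}\label{eq:errors}
 |F|+|g|+|\Omega|\leq C\mathbf 1_Z .
\end{equation}

\begin{lemma}\label{lem:Hodge}
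For every ball $B$ of radius $r\geq1$ there is $\phi\in C^\infty(\overline B)$ such that $w=k-\nabla\phi$ satisfies
\[
 \int_B|w|^2\dd x\leq CV_a(r),\qquad\int_B|w|^4\dd x\leq Cr^a .
\]
\end{lemma}

\begin{proof}
We use the averaged homotopy formula of \cite{IL} and an argument of Hedberg \cite{Hedberg}. Let
\[
 \phi(x):=\fint_B\int_0^1k\bigl(y+t(x-y)\bigr)\cdot(x-y)\dd t\dd y .
\]
Differentiation gives
\[
 \partial_i\phi(x)-k_i(x)=\fint_B\int_0^1t\sum_l\Omega_{il}\bigl(y+t(x-y)\bigr)(x_l-y_l)\dd t\dd y .
\]
Using polar coordinates centered at $x\in B$ and \eqref{eq:errors}, we obtain
\[
 |w(x)|\leq C\int_{Z\cap B}|x-z|^{1-N}\dd z .
\]
Let $f\leq1$ be the Hardy--Littlewood maximal function of $\mathbf 1_{Z\cap B}$. We may assume $|Z\cap B|>0$, so that $f>0$. By \eqref{eq:core}, $|Z\cap B_t(x)|\leq Ct^a$ for all $t>0$. Splitting the integral at $|x-z|=\delta$ and summing over dyadic annuli, we get
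\[
 |w(x)|\leq C\bigl(\delta f(x)+\delta^{a+1-N}\bigr)\qquad\forall\,\delta>0 .
\]
The choice $\delta=f(x)^{-1/(N-a)}$ gives $|w|\leq Cf^\beta$, where $\beta=1-\frac1{N-a}\geq\frac12$.

If $p\beta>1$, the maximal theorem yields $\int_B|w|^p\leq C|Z\cap B|\leq Cr^a$. This covers $p=4$, and also $p=2$ when $a<N-2$. If $a=N-2$, the weak type inequality gives
\[
 \int_B|w|^2\leq C\int_Bf\leq C\int_0^1\min\Bigl\{r^N,\frac{r^{N-2}}t\Bigr\}\dd t\leq Cr^{N-2}(1+\log r).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}

\begin{proof}[Proof of \eqref{eq:growth}]
By Lemma~\ref{lem:Hodge} and \eqref{eq:errors}, we have $\Df(B_r(x))\leq\omega(r):=Cr^{-N}V_a(r)$ for $r\geq1$, and $r\omega(r)$ is nonincreasing on $[1,\infty)$. We apply Theorem~\ref{thm:phase}. Outside $Z$ we use \eqref{eq:polar}, and on $Z$ we use that $e_\kappa(u)$ is bounded. This gives \eqref{eq:growth}, with a vector $\kappa$ that could depend on $x$ and satisfies $|\kappa|^2\leq1-\theta_0<1/3$. However, \eqref{eq:growth} at any one center implies
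\[
 \fint_{B_r}|u|^2\to1-|\kappa|^2,\qquad\fint_{B_r}j\to(1-|\kappa|^2)\kappa\qquad\text{as }r\to\infty .
\]
Hence $\kappa$ is determined by $u$.
\end{proof}

If $\kappa=0$, the first of these limits gives $\sup|u|=1$. Conversely, suppose that $|u(x_n)|\to1$. A subsequence of $u(\cdot+x_n)$ converges to a solution $v$ with $|v(0)|=1$. The function $h=1-|v|^2\geq0$ satisfies $\Delta h\leq2h$, so $h\equiv0$ by the strong maximum principle. Since $v$ inherits \eqref{eq:growth}, we get $\kappa=0$.

If $\kappa=0$ and $a<N-2$, then \eqref{eq:growth} and \eqref{eq:mono} give $e_0(u)\equiv0$. It remains to remove the logarithm from the bound on the potential energy.

\begin{proof}[Proof of \eqref{eq:potential}]
Let $\kappa=0$ and $a=N-2$, and let $Z_L$ be the $L$-neighborhood of $Z$. By the gradient bound, a ball of fixed radius about any point of $Z$ lies in $\{|u|^2<\theta\}$. Fubini's theorem and \eqref{eq:core} then give
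\begin{equation}\label{eq:ZL}
 |Z_L\cap B_r(x)|\leq C_Lr^{N-2}\qquad\forall\,x\in\R^N,\ r\geq1 .
\end{equation}

For every $\varepsilon>0$ there is $L=L(N,\theta,M,\varepsilon)$ such that
\begin{equation}\label{eq:smallh}
 1-\rho^2\leq\varepsilon\quad\text{outside }Z_L .
\end{equation}
Indeed, if this were false, translates of solutions satisfying our hypotheses would converge to a solution $v$ with $|v|^2\geq\theta_1$ on $\R^N$ and $1-|v(0)|^2\geq\varepsilon$. By Proposition~\ref{prop:Liouville}, $v$ is a plane wave. It satisfies \eqref{eq:growth} with $\kappa=0$, so $|v|\equiv1$, which is a contradiction.

Fix $r\geq1$, and set $X:=\sup_x\int_{B_r(x)}|k|^4<\infty$. Write $k=\nabla\phi+w$ in $B_{2r}(x)$ as in Lemma~\ref{lem:Hodge}. The second equation in \eqref{eq:system} becomes
\[
 \Delta\phi=\Div\bigl((1-\rho^2)k+F-w\bigr).
\]
By the interior Calder\'on--Zygmund estimate,
\[
 \int_{B_r(x)}|k|^4\leq C\int_{B_{2r}(x)}\bigl((1-\rho^2)^4|k|^4+|F|^4+|w|^4\bigr)
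 +\frac C{r^N}\Bigl(\int_{B_{2r}(x)}\bigl(|k|^2+|w|^2\bigr)\Bigr)^2 .
\]
The last term is at most $Cr^{N-4}(1+\log r)^2\leq Cr^{N-2}$. We use \eqref{eq:errors}, \eqref{eq:ZL}, \eqref{eq:smallh}, and Lemma~\ref{lem:Hodge}, and we cover $B_{2r}(x)$ by boundedly many balls of radius $r$. This gives
\[
 X\leq C\varepsilon^4X+C_Lr^{N-2},
\]
with $C$ independent of $\varepsilon$. Choosing $\varepsilon$ small, we obtain $X\leq Cr^{N-2}$.

Finally, $t=1-\rho\in[0,1]$ solves
\[
 -\Delta t+\rho(1+\rho)t=\rho|k|^2-g,\qquad\text{where }\rho(1+\rho)\geq1 .
\]
Testing with $\zeta^2t$, where $\zeta$ is as in Lemma~\ref{lem:Cacc}, we conclude that
\[
 \int_{B_r(x)}t^2\leq C\int_{B_{2r}(x)}\bigl(|k|^4+g^2+r^{-2}\bigr)\leq Cr^{N-2}.
\]
Since $1-|u|^2\leq2t+\mathbf 1_Z$, this proves \eqref{eq:potential} and completes the proof of Theorem~\ref{thm:core}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

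\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:liminf}, the set $\{|u|^2<\theta\}$ is bounded for some $\theta\in(2/3,1)$. Thus \eqref{eq:core} holds with $a=0$. Let $\kappa$ be given by Theorem~\ref{thm:core}. Note that $e_\kappa(u)\equiv0$ exactly when $u$ is a plane wave with wave vector $\kappa$.

If $N\geq3$, then $a<N-2$. Hence $e_\kappa(u)\in L^1$, and $u$ is constant when $\kappa=0$. We are in case (i) or (iii).

Let $N=2$, and let $d=\deg(u,\infty)$. If $\kappa=0$, the potential energy is finite by \eqref{eq:potential}, so \eqref{eq:quant} holds by \cite{BMR}. We are in case (i) if $d=0$, and in case (ii) otherwise.

Suppose now that $N=2$ and, after a rotation, $\kappa=(\kappa_1,0)$ with $\kappa_1\neq0$. We show that $d=0$ by computing the Kutta--Joukowski force. Set $\mu=1-\kappa_1^2$, $m=k-\kappa$, and $\sigma=\rho^2-\mu$. Outside $Z$, the terms linear in $\sigma$ cancel in $e_0(u)$, and
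\[
 T_{21}=\mu\kappa_1m_2+O(e_\kappa(u)),\qquad
 T_{22}=-\frac{\mu\kappa_1^2}2-\frac{\kappa_1^4}4-\mu\kappa_1m_1+O(e_\kappa(u)).
\]
For large $r$, the flux of $(T_{21},T_{22})$ through $\partial B_r$ is zero, and the circulation of $m$ along $\partial B_r$ is $2\pi d$. Therefore
\[
 2\pi\mu|\kappa_1d|\leq C\int_{\partial B_r}e_\kappa(u)\dd\mathcal H^1 .
\]
Averaging over $r\in(R,2R)$ and using \eqref{eq:growth}, we get $|\kappa_1d|\leq C(1+\log R)/R$ for all large $R$. Hence $d=0$.

The phase of $u$ is thus single valued outside a disk. Extending it smoothly, we find $\phi\in C^\infty(\R^2)$ such that $k-\nabla\phi$ has compact support. It follows that $\Df(B_r)\leq Cr^{-2}$, with $C$ depending on $u$. Theorem~\ref{thm:phase} and the uniqueness of $\kappa$ give $e_\kappa(u)\in L^1(\R^2)$. We are again in case (i) or (iii).

The last assertion of the theorem follows from Proposition~\ref{prop:Liouville} and $|\kappa|^2<1/3$.
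\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) Since $|u|\to1$, the vector $\kappa$ in Theorem~\ref{thm:main} is zero. For $N\geq3$, only case (i) is then possible.

(b) Let $\mu=4/(4+|c|^2)>2/3$ and $\kappa=\sqrt\mu\,c/2$, and define $u$ by \eqref{eq:Galilei}. Then $|u|^2\to\mu$, so Theorem~\ref{thm:main} applies, with some vector $\kappa'$. Any limit of translates $u(\cdot+x_n)$ with $|x_n|\to\infty$ is a plane wave with wave vector $\kappa$. It satisfies \eqref{eq:growth} with $\kappa'$, so $\kappa'=\kappa$. Case (ii) is excluded because $\psi\to1$. Hence $e_\kappa(u)\in L^1$.

(c) We use a transverse version of Derrick's scaling argument \cite{Derrick}. Let
\[
 \mathcal L\xi:=-\Delta\xi-(1-|u|^2)\xi+2(u\cdot\xi)u .
\]
Stability means that $Q(\xi):=\int\xi\cdot\mathcal L\xi\geq0$ for all $\xi\in C_c^\infty(\R^N;\C)$. By Theorem~\ref{thm:main}, $e_\kappa(u)\in L^1$. We may assume that $\kappa$ lies on the $x_1$-axis, so that $\nabla'u\in L^2$.

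The field $\xi=x'\cdot\nabla'u$ satisfies $\mathcal L\xi=-2\Delta'u$. Let $\zeta_R=\zeta(\cdot/R)$, where $\zeta\in C_c^\infty(B_2)$ equals one on $B_1$. Integration by parts gives
\begin{align*}
 Q(\zeta_R\xi)&=\int|\nabla\zeta_R|^2|\xi|^2-2\int\zeta_R^2\,\xi\cdot\Delta'u\\
 &=(3-N)\int\zeta_R^2|\nabla'u|^2+O\Bigl(\int_{B_{2R}\setminus B_R}|\nabla'u|^2\Bigr).
\end{align*}
If $N\geq4$, stability forces $\nabla'u=0$. If $N=3$, then $Q(\zeta_R\xi)\to0$. The Cauchy--Schwarz inequality for the nonnegative form $Q$ gives $\int\eta\cdot\mathcal L\xi=0$ for every test function $\eta$. Thus $\Delta'u=0$, and since $u$ is bounded, again $\nabla'u=0$. The integrable function $e_\kappa(u)$ is then independent of $x'$, so it vanishes.
\end{proof}

\section{Sharpness of the threshold}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(a)}]
Fix $s\in(\mu,2/3)$ and put $J=s\sqrt{1-s}$. The map $u=\rho(x_1)e^{i\phi(x_1)}$ solves \eqref{eq:GL} if $\phi'=J\rho^{-2}$ and
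\[
 \rho''=J^2\rho^{-3}-\rho+\rho^3 .
\]
The right-hand side vanishes at $\rho=\sqrt s$, where its derivative is $6s-4<0$. This equilibrium is therefore a center. Any sufficiently small nonconstant periodic orbit around it gives the required solution.
\end{proof}

For part (b) we perturb a decaying solution of the linearized equation. Guti\'errez \cite{Gutierrez} used this idea to construct solutions of \eqref{eq:GL} that tend to zero.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(b)}]
By \eqref{eq:Galilei}, it suffices to prove the statement about \eqref{eq:TW}. Take the velocity to be $(c,0,\dots,0)$ with $c>\sqrt2$, and write $\psi=1+w_1+iw_2$. Then \eqref{eq:TW} becomes
\begin{equation}\label{eq:w}
 -\Delta'w+Hw=P(w),\qquad w=(w_1,w_2).
\end{equation}
Here $P$ is a polynomial with terms of degrees two and three, and $H$ is the real differential operator in $x_1$ with Hermitian symbol
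\[
 \begin{pmatrix}\xi^2+2&ic\xi\\-ic\xi&\xi^2\end{pmatrix}.
\]
Its eigenvalues are $\lambda_\pm(\xi)=\xi^2+1\pm\sqrt{1+c^2\xi^2}\geq-c^2/4$. The eigenvalue $\lambda_-$ is negative on the nonempty open set $\Sigma=\{0<\xi^2<c^2-2\}$.

We look for $w$ depending on $x_1$ and $r=|x'|$. Set $\gamma=(N-2)/2>2$ and $\nu=\gamma-\frac12$, so that $\Delta'=\partial_r^2+2\gamma r^{-1}\partial_r$. Let $Y$ be the Banach space of continuous maps $w\colon[0,\infty)\to H^1(\R;\R^2)$ with
\[
 \|w\|_Y:=\sup_{r\geq0}(1+r)^\gamma\|w(r)\|_{H^1}<\infty .
\]

A Green function of $-\Delta'+\lambda$ on radial functions, with respect to $t^{2\gamma}\dd t$, is the real symmetric kernel given for $r\leq t$ by
\[
 G_\lambda(r,t)=(rt)^{-\nu}
 \begin{cases}
 I_\nu(br)K_\nu(bt),&\lambda=b^2>0,\\
 (2\nu)^{-1}(r/t)^\nu,&\lambda=0,\\
 -\frac\pi2J_\nu(br)Y_\nu(bt),&\lambda=-b^2<0,
 \end{cases}
\]
where $b>0$ and $I_\nu,K_\nu,J_\nu,Y_\nu$ are the Bessel functions. We claim that, uniformly for $\lambda\geq-c^2/4$,
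\begin{equation}\label{eq:Green}
 |G_\lambda(r,t)|\leq C\bigl(t^{1-2\gamma}+(1+r)^{1-\gamma}(1+t)^{-\gamma}\bigr),\qquad r\leq t .
\end{equation}
For $\lambda\geq0$, the maximum principle gives $0\leq G_\lambda\leq G_0=Ct^{1-2\gamma}$. For $\lambda=-b^2$, we use $|J_\nu(z)|\leq Cz^\nu(1+z)^{-\gamma}$ and $|Y_\nu(z)|\leq C(z^{-\nu}+z^{-1/2})$. If $bt\leq1$, these bounds give $|G_\lambda|\leq Ct^{1-2\gamma}$. If $bt\geq1$, then $b\leq c/2$ and $t\geq2/c$, and they give
\[
 |G_\lambda(r,t)|\leq Cb^{\gamma-1}(1+br)^{-\gamma}t^{-\gamma}\leq C(1+r)^{1-\gamma}(1+t)^{-\gamma}.
\]
This proves \eqref{eq:Green}. Since $\gamma>2$, integration over $t<r$ and $t>r$ yields
\begin{equation}\label{eq:GreenInt}
 \int_0^\infty\sup_{\lambda\geq-c^2/4}|G_\lambda(r,t)|\,\frac{t^{2\gamma}}{(1+t)^{2\gamma}}\dd t\leq C(1+r)^{-\gamma}.
\end{equation}

Define $G_H(r,t)$ by the functional calculus of $H$. It is a Fourier multiplier in $x_1$ that preserves real-valued functions. Its norm on $H^1$ is at most the supremum appearing in \eqref{eq:GreenInt}. Set
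\[
 \mathcal N(w)(r):=\int_0^\infty G_H(r,t)P(w(t))\,t^{2\gamma}\dd t .
\]
This is continuous in $r$ by dominated convergence. Because $H^1(\R)$ is an algebra, \eqref{eq:GreenInt} gives
\[
 \|\mathcal N(w)-\mathcal N(\tilde w)\|_Y\leq C\bigl(\|w\|_Y+\|\tilde w\|_Y\bigr)\|w-\tilde w\|_Y
\]
on the unit ball of $Y$.

Choose a nonzero $q\in C_c^\infty(\Sigma;\C^2)$ such that $q(\xi)$ lies in the eigenspace of $\lambda_-(\xi)$ and $q(-\xi)=\overline{q(\xi)}$. The form of the symbol shows that $q_1\neq0$ wherever $q\neq0$. Let $w^0$ be the real-valued function whose Fourier transform in $x_1$ is
\[
 q(\xi)\,(b(\xi)r)^{-\nu}J_\nu(b(\xi)r),\qquad b(\xi)=\sqrt{-\lambda_-(\xi)} .
\]
Then $w^0\in Y$ and $-\Delta'w^0+Hw^0=0$. By Plancherel's theorem and the asymptotics of $J_\nu$,
\begin{equation}\label{eq:radiation}
 \lim_{R\to\infty}\frac1R\int_0^R\|w^0_1(r)\|_{L^2}^2\,r^{2\gamma}\dd r>0 .
\end{equation}

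For small $\varepsilon>0$, the contraction principle gives $w\in Y$ with $w=\varepsilon w^0+\mathcal N(w)$ and $\|w-\varepsilon w^0\|_Y\leq C\varepsilon^2$. It is a bounded distributional solution of \eqref{eq:w}, hence smooth. It tends to zero at infinity, since $\|w(r)\|_{H^1}\to0$ as $r\to\infty$ and $\{w(r):r\leq R\}$ is compact in $H^1(\R)$ for every $R$. Finally,
\[
 \bigl\||\psi(r)|^2-1-2\varepsilon w_1^0(r)\bigr\|_{L^2}\leq C\varepsilon^2(1+r)^{-\gamma}.
\]
For small $\varepsilon$, this and \eqref{eq:radiation} give
\[
 \liminf_{R\to\infty}\frac1R\int_{\{|x'|<R\}}(1-|\psi|^2)^2\dd x>0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.
\bibitem{BrezisComments} H. Brezis, \emph{Comments on two notes by L. Ma and X. Xu}, C. R. Math. Acad. Sci. Paris 349 (2011), 269--271.
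\bibitem{Brezis} H. Brezis, \emph{Some of my favorite open problems}, Rend. Lincei Mat. Appl. 34 (2023), 307--335.
\bibitem{BMR} H. Brezis, F. Merle, and T. Rivi\`ere, \emph{Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$}, Arch. Rational Mech. Anal. 126 (1994), 35--58.
\bibitem{CLWY} H.-G. Chen, Y. Liu, J. Wei, and W. Yang, \emph{On Brezis' open problem 2.4}, arXiv:2610.34979.
\bibitem{CWYY} H.-G. Chen, J. Wei, H. Yan, and W. Yang, \emph{Finite potential energy for entire solutions of the planar Ginzburg--Landau equation}, arXiv:2607.17490.
\bibitem{DDMR} J. D\'avila, M. del Pino, M. Medina, and R. Rodiac, \emph{Interacting helical vortex filaments in the three-dimensional Ginzburg--Landau equation}, J. Eur. Math. Soc. 24 (2022), 4143--4199.
\bibitem{Derrick} G. H. Derrick, \emph{Comments on nonlinear wave equations as models for elementary particles}, J. Math. Phys. 5 (1964), 1252--1254.
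\bibitem{Eckhaus} W. Eckhaus, \emph{Studies in Non-Linear Stability Theory}, Springer, 1965.
\bibitem{Evans} L. C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal. 95 (1986), 227--252.
\bibitem{FarinaTwo} A. Farina, \emph{Two results on entire solutions of Ginzburg--Landau system in higher dimensions}, J. Funct. Anal. 214 (2004), 386--395.
\bibitem{FarinaLiouville} A. Farina, \emph{A Liouville property for Ginzburg--Landau systems}, Anal. Appl. 5 (2007), 285--290.
\bibitem{FarinaClass} A. Farina, \emph{On the classification of entire local minimizers of the Ginzburg--Landau equation}, Contemp. Math. 595 (2013), 231--236.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{Gravejat} P. Gravejat, \emph{A non-existence result for supersonic travelling waves in the Gross--Pitaevskii equation}, Comm. Math. Phys. 243 (2003), 93--103.
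\bibitem{GravejatDecay} P. Gravejat, \emph{Decay for travelling waves in the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 591--637.
\bibitem{GLQW} C. Gui, S. Lai, G. Qin, and J. Wei, \emph{Planar Gross--Pitaevskii traveling waves at every subsonic speed}, arXiv:2609.08906.
\bibitem{Gutierrez} S. Guti\'errez, \emph{Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. 328 (2004), 1--25.
\bibitem{Hedberg} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.
\bibitem{IL} T. Iwaniec and A. Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. 125 (1993), 25--79.
\bibitem{LYYYZ} X. Lin, D. Yang, S. Yang, W. Yuan, and Y. Zhang, \emph{A solution of Problem 2.5 by Brezis on the planar Ginzburg--Landau equation}, arXiv:2609.19020.
\bibitem{LZstable} Y. Liu and L. Zhao, \emph{Stable solutions of the Ginzburg--Landau equation}, arXiv:2612.09577.
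\bibitem{LZmin} Y. Liu and L. Zhao, \emph{Global minimizers of the Ginzburg--Landau equation}, arXiv:2612.24720.
\bibitem{Maris} M. Mari\c s, \emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, Ann. of Math. 178 (2013), 107--182.
\bibitem{Mironescu} P. Mironescu, \emph{Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale}, C. R. Acad. Sci. Paris S\'er. I Math. 323 (1996), 593--598.
\bibitem{PS} A. Pigati and D. Stern, \emph{Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices}, Ars Inven. Anal. (2023).
\bibitem{SS} E. Sandier and I. Shafrir, \emph{Small energy Ginzburg--Landau minimizers in $\R^3$}, J. Funct. Anal. 272 (2017), 3946--3964.
\end{thebibliography}

\end{document}
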